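\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\T}{\Theta}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title{Finiteness of arithmetic groups with a large reflection subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for each $\e>0$, only finitely many maximal arithmetic lattices in $\Isom(\HH^n)$, over all $n\geq 3$, contain a reflection group of critical exponent at least $n-2+\e$. For Kleinian groups the threshold is $1$, which is optimal. We also prove that, with finitely many exceptions, the stabilizer of a chamber has critical exponent greater than $n-1-\e$.
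\end{abstract}

\maketitle

\section{Introduction}

By a reflection group we mean any discrete group $W<\Isom(\HH^n)$, $n\geq2$, generated by reflections. It may have infinite covolume and infinitely many generators. If $\G$ is a lattice and $W$ is generated by all the reflections in $\G$, then $\G=W\rtimes\T$, where $\T$ is the stabilizer of a chamber $P$ of $W$. We measure the two factors by their critical exponents $\delta(W),\delta(\T)\in[0,n-1]$. When $P$ has finite volume, these are $n-1$ and $0$, and this is known to happen for only finitely many maximal arithmetic lattices. (Lattices are always counted up to conjugacy.) Our main theorems say that almost all maximal arithmetic lattices are very far from this case. Given $\e>0$, all but finitely many of them, taking all dimensions together, satisfy
$$\delta(W)<\max\left(n-2,\frac{n-1}{2}\right)+\e \qquad\text{and}\qquad \delta(\T)>n-1-\e .$$
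In dimension $3$ one has $\delta(W)>1$ as soon as $\G$ contains one reflection. So along any infinite sequence of such maximal arithmetic Kleinian groups, $\delta(W)$ tends to $1$, the least possible value, and $\delta(\T)$ tends to $2$, the greatest.

The finiteness theorem for chambers of finite volume is due to Long--Maclachlan--Reid \cite{LMR} for $n=2$, to Agol \cite{Agol} for $n=3$, and to Agol--Belolipetsky--Storm--Whyte \cite{ABSW} and Nikulin \cite{Nik07} in general. The dimension had been bounded by Vinberg \cite{Vin84}, Prokhorov \cite{Pro} and Khovanskii \cite{Kho} (see Guo--Zheng \cite{GZ} for a recent improvement). The results that we know of for chambers of infinite volume concern groups $\T$ which virtually fix a vector. For integral lattices, these go back to Nikulin \cite{Nik14} and were extended to all ranks at once by Grabbel--Martin--Mezzedimi--Raitz von Frentz--Schmidt \cite{GMMRS}. Thin reflection subgroups of arithmetic groups are plentiful, as shown by Bogachev--Kolpakov \cite{BK}, and we know of no earlier finiteness theorem in terms of their critical exponents.

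Like Agol, we estimate a Neumann eigenvalue of $P$. Since $P$ may have infinite volume, we use the bottom of the spectrum, as Phillips--Sarnak \cite{PS} did for Schottky groups. In place of conformal volume we use the IMS localization formula \cite{Simon}, which shows that $\delta(W)$ is almost attained by the walls meeting a single ball of bounded radius. These walls play the role of Nikulin's narrow part of a polyhedron \cite{Nik80}. We then bound the degree of the field with the arithmetic Margulis lemma of Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR}, following Fisher--Hurtado \cite{FH}. The idea of studying the density of the mirrors by a compactness argument for invariant measures comes from Raimbault \cite{Rai}. No automorphic forms are needed.

In the last section we discuss sharpness and give applications to hyperbolic lattices and to integral sphere packings.

\section{Critical exponents of reflection groups}

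We use the hyperboloid model in $\RR^{n,1}$, with inner product $(\ ,\ )$. The \emph{mirrors} of a reflection group $W$ are the fixed hyperplanes of its reflections. They form a locally finite family, and cut $\HH^n$ into closed convex \emph{chambers}. The \emph{walls} of a chamber $P$ are the mirrors containing its facets.

\begin{definition}
For a discrete group $\Delta<\Isom(\HH^n)$, the \emph{critical exponent} $\delta(\Delta)$ is the infimum of those $s\geq0$ for which $\sum_{\gamma\in\Delta}e^{-s\,d(x,\gamma x)}$ converges. We write $\lambda_0(\Delta)$ for the infimum of the Rayleigh quotient $\int|\nabla f|^2/\int f^2$ over non-zero compactly supported Lipschitz functions $f$ on $\HH^n/\Delta$.
\end{definition}

Since the quotient is complete, Lipschitz functions with $f,|\nabla f|\in L^2$ may also be used. For a reflection group, the test functions are functions on $P$, subject to no boundary condition. We will use the following standard facts.

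\medskip
Fact 1 (see \cite{Vin85}): $W$ acts simply transitively on the chambers, and the reflections in the walls of $P$ are Coxeter generators of $W$. The inward unit normals of two walls have product $-\cos(\pi/m)$, $m\geq2$, or product $\leq-1$. The stabilizer of a point of $P$ is generated by the reflections in the walls through it. For $x,y\in P$ and $w\in W$, we have $d(x,y)\leq d(x,wy)$.

\medskip
Fact 2 (see \cite{Vin85}): The reflections in a set $J$ of walls of $P$ generate a group $W_J$. The intersection $P_J\supset P$ of the corresponding half-spaces is a chamber of $W_J$.

\medskip
Fact 3 (Elstrodt--Patterson--Sullivan, see \cite{Sul}): Let $\delta=\delta(\Delta)$. If $\delta\geq\frac{n-1}{2}$, then $\lambda_0(\Delta)=\delta(n-1-\delta)$. Otherwise $\lambda_0(\Delta)=\frac{(n-1)^2}{4}$. The proof, which sums the Green's function of $\HH^n$ over $\Delta$, allows torsion. In both cases,
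$$n-1-\delta(\Delta)\leq4\lambda_0(\Delta).$$

Fact 4: If $\Delta$ preserves a totally geodesic subspace of dimension $m\geq1$, then $\delta(\Delta)\leq m-1$. Call $\Delta$ \emph{elementary} if it fixes a point of $\HH^n\cup\partial\HH^n$ or preserves a geodesic. An elementary discrete group has $\delta\leq\frac{n-1}{2}$, and a virtually solvable discrete group is elementary.

\medskip
Throughout, we put $\sigma_n=\max(n-2,\frac{n-1}{2})$.

\section{Mirrors near a point}

We first need a Margulis lemma for reflections, with a constant that does not depend on $n$. Call a group \emph{dihedral} if it is generated by at most two reflections.

\begin{lemma}\label{near}
There is an absolute constant $\tau>0$ with the following property. Let $P$ be a chamber of a reflection group $W<\Isom(\HH^n)$, let $x\in P$, and let $J$ be the set of walls of $P$ at distance $\leq\tau$ from $x$. Then
\begin{enumerate}
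\item $|J|\leq3n$, and $W_J$ is virtually abelian;
\item there are at most $36n^2$ dihedral subgroups of $W$ such that every mirror of $W$ at distance $\leq\tau$ from $x$ is a mirror of one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many Coxeter diagrams with at most $10$ vertices and with labels at most $7$. Choose $c>0$ so that every negative eigenvalue of their Gram matrices is $\leq-c$, and choose $\tau$ with $10\sinh^2\tau<c$.

Write the inward unit normals of the walls in $J$ as $e_i=u_i+s_ix$, with $u_i\perp x$ and $|s_i|\leq\sinh\tau$. Then $(e_i,e_j)=(u_i,u_j)-s_is_j$. Hence the Gram matrix of any $10$ or fewer of the $e_i$ has all its eigenvalues $>-c$.

Consider a connected component of the diagram of $J$ with at least three vertices. Suppose that some product $(e_i,e_j)$ in it is $\leq-\cos(\pi/7)$. Adding a neighbouring vertex, we get a $3\times3$ Gram matrix whose entries are at most those of the $(2,3,7)$ triangle. By Perron--Frobenius it has an eigenvalue $\leq-c$, which is impossible. So all the labels in the component are at most $6$. If its Gram matrix were not positive semidefinite, a minimal subdiagram with that property would be the diagram of a hyperbolic simplex of finite volume. Such a diagram has at most $10$ vertices \cite[6.8, 6.9]{Hum}, so this is impossible too.

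Thus each component has at most two vertices, or is of finite or affine type, and $W_J$ is virtually abelian. Each component is a tree or a cycle, so at least a third of the $e_i$ are mutually orthogonal. This gives $|J|\leq3n$.

A component of finite type with $k\neq2$ vertices has at most $4k^2$ reflections. The reflections of an affine component with $k$ vertices fall into at most $4k^2$ parallel classes, each of which generates a dihedral group. So at most $4|J|^2\leq36n^2$ dihedral groups contain all the reflections of $W_J$.

Finally, let $H$ be a mirror of $W$ containing a point $y$ with $d(x,y)\leq\tau$. Choose $w\in W_J$ with $wy\in P_J$. By fact 1 for $W_J$, we have $d(x,wy)\leq\tau$, so $wy\in P$. All the walls of $P$ through $wy$ are in $J$. Hence the reflection in $wH$ lies in $W_J$, and so does the reflection in $H$.
\end{proof}

From now on, $t=\tau/3$. If $\G$ is a lattice and $W$ is a normal reflection subgroup, let $\beta(\G,W)$ be the proportion of the volume of $\HH^n/\G$ which lies at distance $<t$ from the mirrors of $W$.

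\begin{lemma}\label{sparse}
$\beta(\G,W)\leq144n^2/\cosh^{n-1}(2t)$.
\end{lemma}

\begin{proof}
Let $S$ be the set of points which have a unique nearest mirror, at a distance $s\in(0,t)$. Up to a null set, this is the $t$-neighbourhood of the mirrors. Let $\Phi:S\to\HH^n$ move each point a distance $2t$ perpendicularly away from its nearest mirror. This map is $\G$-equivariant, and its Jacobian is
$$\left(\frac{\cosh(s+2t)}{\cosh s}\right)^{n-1}\geq\cosh^{n-1}(2t).$$
By the change of variables formula, it suffices to show that $\Phi$ is at most $144n^2$ to one.

A preimage $x$ of a point $x'$ is determined by its nearest mirror $H$, and $2t<d(x',H)<\tau$. By lemma \ref{near}, it suffices to show that at most four mirrors of a dihedral subgroup $D<W$ occur in this way.

Let $y$ be the point of $H$ nearest to $x$. No other mirror meets the segment $[y,x]$. The segment $[y,x']$ therefore starts into the interior of a chamber of $D$ which has $H$ as a wall. If $x'$ lies in the interior of this chamber, then $H$ is a wall of the chamber of $D$ containing $x'$. This leaves at most two possibilities for $H$.

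Otherwise the segment meets the other wall $H'$ of the chamber, at a point of $[x,x']$. Then $H'$ meets the closed ball of radius $2t$ about $x'$, while $H$ does not. The mirrors of $D$ belong to a pencil, which is linearly or cyclically ordered, and those which meet a given ball are consecutive. Since $H$ and $H'$ are neighbours in this order, there are again at most two possibilities for $H$.
\end{proof}

\section{Eigenvalue bounds}

Let $\{\psi_\alpha\}$ be a locally finite family of locally Lipschitz functions on $P$ with $\sum\psi_\alpha^2=1$. Since $\sum\psi_\alpha\nabla\psi_\alpha=0$, every test function $f$ satisfies the IMS formula
\begin{equation}\label{ims}
\sum_\alpha\int_P|\nabla(\psi_\alpha f)|^2=\int_P|\nabla f|^2+\int_P\Big(\sum_\alpha|\nabla\psi_\alpha|^2\Big)f^2 .
\end{equation}
So if $\sum|\nabla\psi_\alpha|^2\leq K$ almost everywhere, then the Rayleigh quotient of some $\psi_\alpha f$ exceeds that of $f$ by at most $K$. We apply this with two different families. The first is supported on the horospherical boxes familiar from the computation of the asymptotic dimension of $\HH^n$.

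\begin{theorem}\label{local}
Let $W<\Isom(\HH^n)$ be a reflection group with chamber $P$, and let $\e>0$. There is a closed ball of radius $5n/\e$ such that the set $J$ of walls of $P$ meeting it satisfies
$$\lambda_0(W_J)<\lambda_0(W)+\e^2 .$$
\end{theorem}

\begin{proof}
Let $\chi(u)=\cos(\pi u/2)$ for $|u|\leq1$, and $\chi(u)=0$ otherwise. Then
$$\sum_{j\in\ZZ}\chi(u-j)^2=1,\qquad \sum_{j\in\ZZ}\chi'(u-j)^2=\frac{\pi^2}{4}\quad\text{a.e.}$$
Put $r=2\sqrt n/\e$ and $L_j=re^{(j+1)r}$. In upper half-space coordinates $(z,y)$, define
$$\psi_{j,m}(z,y)=\chi\Big(\frac{\log y}{r}-j\Big)\prod_{i=1}^{n-1}\chi\Big(\frac{z_i}{L_j}-m_i\Big),\qquad j\in\ZZ,\ m\in\ZZ^{n-1}.$$
The squares of these functions sum to $1$. On the support of $\psi_{j,m}$ we have $y/L_j\leq1/r$. Hence
$$\sum_{j,m}|\nabla\psi_{j,m}|^2\leq\frac{\pi^2}{4r^2}+(n-1)\frac{\pi^2}{4r^2}=\frac{\pi^2}{16}\e^2<\e^2 .$$
Any point of the support of $\psi_{j,m}$ may be reached from $(L_jm,e^{(j+1)r})$ by a horizontal path of length $\leq r\sqrt{n-1}$ followed by a vertical path of length $\leq2r$. So the support lies in a ball of radius $(2+\sqrt n)r\leq5n/\e$.

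Apply (\ref{ims}) to a test function whose Rayleigh quotient is close enough to $\lambda_0(W)$. We obtain a non-zero function $g=\psi_{j,m}f$ on $P$ with Rayleigh quotient $<\lambda_0(W)+\e^2$. Let $B$ be a ball of radius $5n/\e$ containing the support of $\psi_{j,m}$, and let $J$ be the set of walls meeting $B$. Since $B$ meets $P$, it lies on the same side of every other wall as $P$ does. So $P_J\cap B=P\cap B$. Extended by zero, $g$ is a test function on $P_J$ with the same Rayleigh quotient.
\end{proof}

The second family is adapted to the walls. It will serve to bound the dimension.

\begin{lemma}\label{dimension}
There is an $n_0$ such that for $n\geq n_0$, every reflection group $W<\Isom(\HH^n)$ has $\delta(W)<n-2$.
\end{lemma}

\begin{proof}
For each wall $H$ of $P$, let $\theta_H(x)=\frac{\pi}{2}\min(1,d(x,H)/\tau)$. For each finite set $J$ of walls, let
$$\psi_J=\prod_{H\in J}\cos\theta_H\prod_{H\notin J}\sin\theta_H .$$
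Locally, the vector $(\psi_J)_J$ is the tensor product of finitely many unit vectors $(\cos\theta_H,\sin\theta_H)$. So $\sum\psi_J^2=1$, and lemma \ref{near} gives
$$\sum_J|\nabla\psi_J|^2=\sum_H|\nabla\theta_H|^2\leq\frac{3\pi^2n}{4\tau^2}\quad\text{on }P.$$
The function $\psi_Jf$ vanishes on the walls outside $J$, so it extends by zero to a test function on $P_J$. If it is non-zero, then all the walls in $J$ pass within $\tau$ of one point of $P$. In that case $W_J$ is virtually abelian, and $\lambda_0(W_J)=(n-1)^2/4$ by facts 3 and 4. Now (\ref{ims}) gives
$$\lambda_0(W)\geq\frac{(n-1)^2}{4}-\frac{3\pi^2n}{4\tau^2}.$$
For large $n$ this exceeds $n-2$, and then $\delta(W)<n-2$ by fact 3.
\end{proof}

For the stabilizer of a chamber, we need a bound in the other direction.

\begin{lemma}\label{stabilizer}
Let $W$ be a normal reflection subgroup of a lattice $\G$, and let $\T<\G$ be the stabilizer of a chamber $P$ of $W$. If $\beta=\beta(\G,W)<1$, then
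$$n-1-\delta(\T)\leq\frac{4\beta}{t^2(1-\beta)}.$$
\end{lemma}

\begin{proof}
Let $f(x)=\min(1,d(x,\partial P)/t)$ on $P$, and $f=0$ outside $P$. This is a Lipschitz function on $\HH^n/\T$. Since $\G=W\rtimes\T$, the space $P/\T$ is identified with $\HH^n/\G$ up to a null set. Writing $v=\Vol(\HH^n/\G)$, we get $\int|\nabla f|^2\leq\beta v/t^2$ and $\int f^2\geq(1-\beta)v$. Now use the last inequality of fact 3.
\end{proof}

\section{Frames in arithmetic groups}

Join two hyperplanes by an edge if their normals are not orthogonal. This divides any set of hyperplanes into connected components. There are at most $n$ of them, since normals from different components are orthogonal. The \emph{span} of a set of hyperplanes is the span of their normals.

\begin{definition}
A \emph{frame} is a connected set of $n+1$ hyperplanes which spans $\RR^{n,1}$. It is an \emph{$R$-frame} if all its hyperplanes meet one closed ball of radius $R$.
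\end{definition}

\begin{lemma}\label{frame}
\begin{enumerate}
\item A connected set of hyperplanes which spans $\RR^{n,1}$ contains a frame.
\item The reflections in a frame act irreducibly on $\RR^{n,1}\otimes\CC$.
\item If $J$ is a set of walls with $\delta(W_J)>\sigma_n$, then $J$ contains a frame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a maximal connected subset with independent normals, and let $U$ be its span. By maximality, each normal lies either in $U$ or in $U^\perp$. By connectedness, they all lie in $U$.

(2) A subspace invariant under a reflection either contains its normal or is orthogonal to it. By connectedness, the same alternative holds for all the normals of the frame.

(3) The spans of the components of $J$ are mutually orthogonal and $W_J$-invariant. If they were all positive semidefinite, so would be their sum, and its orthogonal complement would contain a non-zero vector $v$ with $(v,v)\leq0$. Then $W_J$ would be elementary, contrary to $\delta(W_J)>\frac{n-1}{2}$. So the span $U$ of some component is indefinite. By fact 4, $n-2<\delta(W_J)\leq\dim U-2$. Hence $U=\RR^{n,1}$, and (1) applies.
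\end{proof}

We use two results on arithmetic groups. The first is due to Vinberg \cite{Vin67}. An arithmetic lattice $\G<\Isom(\HH^n)$ which contains a reflection is, in suitable coordinates, commensurable with $O(q,R_k)$. Here $k\subset\RR$ is a totally real number field with ring of integers $R_k$, and $q$ is a quadratic form over $k$ of signature $(n,1)$, which is definite under every other embedding of $k$. The second is the arithmetic Margulis lemma, which rests on Breuillard's height gap theorem. We quote it in the form given in \cite[Lemma 1.3]{FH}.

\begin{theorem}[\cite{FHR}]\label{margulis}
There is a constant $\mu_n>0$ such that for $\G$ as above and every $x\in\HH^n$, the elements $\gamma\in\G$ with $d(x,\gamma x)\leq\mu_n[k:\QQ]$ generate a virtually solvable group.
\end{theorem}

\begin{theorem}\label{northcott}
For fixed $n$ and $R$, only finitely many maximal arithmetic lattices in $\Isom(\HH^n)$ contain the reflections in an $R$-frame.
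\end{theorem}

\begin{proof}
Let $\G$ be such a lattice, with field $k$ and form $q$, and let $V\subset\RR^{n,1}$ be the underlying $k$-vector space. Let $e_0,\dots,e_n$ be the unit normals of the frame, $r_i$ the reflections, and $\Delta$ the group they generate.

First, every reflection $r\in\G$ lies in $\End_k(V)$. Indeed, some normal subgroup of finite index in $\G$ lies in $O(q,R_k)$, and it spans $\End_k(V)$ over $k$ by Borel density. So $r$ normalizes $\End_k(V)$. By the Skolem--Noether theorem, $r$ is a real multiple of an element of $\End_k(V)$. Since $\tr r=n-1\neq0$, the multiplier lies in $k$. Let $W$ be generated by all the reflections of $\G$. Each element of $W$ has a power in $O(q,R_k)$, so its trace lies in $R_k$.

Next, the frame determines $k$ and $\End_k(V)$. Rescale $V$ so that it contains $v_0=e_0$. This multiplies $q$ by an element of $k$. Moving outward along a spanning tree of the frame, whenever $j$ follows $i$ put
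$$v_j=v_i-r_jv_i=2(v_i,e_j)e_j .$$
The $v_j$ form a $k$-basis of $V$, and they depend only on the frame and the tree. Let $k_0\subset k$ be the field generated by the products $(v_i,v_j)$. An embedding of $k$ which is the identity on $k_0$ leaves $q$ indefinite, so it is the identity. Therefore $k=k_0$.

Now we show that there are finitely many possible frames. By lemma \ref{frame}(2), $\Delta$ is not elementary, so it is not virtually solvable. Each $r_i$ moves the centre of the ball by at most $2R$. Theorem \ref{margulis} then gives $[k:\QQ]<2R/\mu_n$. The number
$$4(e_i,e_j)^2=\frac{4(v_i,v_j)^2}{(v_i,v_i)(v_j,v_j)}=\tr(r_ir_j)-(n-3)$$
lies in $R_k$. It is at most $4\cosh^2(2R)$, and its images under the other embeddings of $k$ lie in $[0,4]$ by the Cauchy--Schwarz inequality. There are finitely many algebraic integers of bounded degree with bounded conjugates. So there are finitely many Gram matrices, and hence finitely many frames up to isometry.

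We may therefore fix the frame, and with it $k$ and $\End_k(V)$. By lemma \ref{frame}(2) and Burnside's theorem, $\Delta$ spans $\End_k(V)$ over $k$. The ring $\mathcal E=R_k[W]$ satisfies
$$R_k[\Delta]\subset\mathcal E\subset\{a\in\End_k(V)\mid\tr(a\Delta)\subset R_k\}.$$
The outer two terms are $R_k$-lattices of full rank, so $\mathcal E$ is one of finitely many orders. The group $\G$ normalizes $W$, so it normalizes the arithmetic lattice $\mathcal E^*\cap\Isom(\HH^n)$. The normalizer of a lattice is a lattice. Since $\G$ is maximal, it equals this normalizer, and so it is determined by $\mathcal E$.
\end{proof}

\section{Finiteness of arithmetic groups with a large reflection subgroup}

We can now prove the two main theorems.

\begin{theorem}\label{thin}
Let $\e>0$. Taking all $n\geq2$ together, only finitely many maximal arithmetic lattices in $\Isom(\HH^n)$ contain a reflection group $W$ with $\delta(W)\geq\sigma_n+\e$.
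\end{theorem}

\begin{proof}
By lemma \ref{dimension}, $n<n_0$, so we may fix $n$. Since $\sigma_n\geq\frac{n-1}{2}$, fact 3 gives
$$\lambda_0(W)\leq(\sigma_n+\e)(n-1-\sigma_n-\e)\leq\sigma_n(n-1-\sigma_n)-\e^2 .$$
By theorem \ref{local}, there is a set $J$ of walls, all meeting a ball of radius $5n/\e$, with $\lambda_0(W_J)<\sigma_n(n-1-\sigma_n)$. By fact 3 again, $\delta(W_J)>\sigma_n$. So $J$ contains a $(5n/\e)$-frame by lemma \ref{frame}(3), and theorem \ref{northcott} applies.
\end{proof}

\begin{theorem}\label{fat}
For every $\e>0$, there are $N$ and $R$ with the following property. Let $\G<\Isom(\HH^n)$ be any lattice, $W$ a normal reflection subgroup, and $\T<\G$ the stabilizer of a chamber of $W$. If $\delta(\T)\leq n-1-\e$, then $n\leq N$, and the mirrors of $W$ contain an $R$-frame. In particular, this happens for only finitely many maximal arithmetic lattices $\G$.
\end{theorem}

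\begin{proof}
Lemma \ref{stabilizer} gives $\beta(\G,W)\geq b$, where $b=\e t^2/(4+\e t^2)$. Lemma \ref{sparse} then bounds $n$ in terms of $\e$. The frame is provided by the next lemma.

\begin{lemma}
Given $n$ and $b>0$, there is an $R$ such that whenever $\beta(\G,W)\geq b$, the mirrors of $W$ contain an $R$-frame.
\end{lemma}

\begin{proof}
Otherwise there are pairs with $\beta(\G_i,W_i)\geq b$ such that the set $\mathcal M_i$ of mirrors of $W_i$ contains no $i$-frame. Let $G=\Isom(\HH^n)$, and let $\mathcal K$ be the compact metrizable $G$-space of closed sets of hyperplanes, with the Chabauty topology. The map $g\G_i\mapsto g\mathcal M_i$ carries the invariant probability measure on $G/\G_i$ to a $G$-invariant probability measure $\nu_i$ on $\mathcal K$. Let $\nu$ be a weak limit of a subsequence.

Fix $o\in\HH^n$. The sets which contain a hyperplane at distance $\leq t$ from $o$ form a closed subset of $\mathcal K$. Its $\nu_i$-measure is at least $b$, so its $\nu$-measure is at least $b$. For each $\rho$, the sets which contain a frame whose hyperplanes all meet the open ball of radius $\rho$ about $o$ form an open subset of $\mathcal K$. It is $\nu_i$-null for $i\geq\rho$, so it is $\nu$-null.

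Thus the non-empty sets without a frame have positive $\nu$-measure. By lemma \ref{frame}(1), each of the finitely many components of such a set spans a proper non-zero subspace of $\RR^{n,1}$. Choosing a component uniformly at random, we obtain a non-zero finite $G$-invariant measure on the space of proper non-zero subspaces. By Furstenberg's form of the Borel density theorem \cite{Fur}, such a measure is supported on subspaces invariant under the identity component of $G$. There are none, a contradiction.
\end{proof}

The last assertion of the theorem now follows from theorem \ref{northcott}.
\end{proof}

\section{Conclusion}

An arithmetic maximal reflection group of finite covolume has critical exponent $n-1$, and is the full reflection subgroup of any maximal lattice containing it. So either main theorem implies that there are finitely many such groups. Lemmas \ref{sparse} and \ref{stabilizer} also show that $n-1-\delta(\T)$ is exponentially small in $n$ for every lattice, arithmetic or not.

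The threshold in theorem \ref{thin} is optimal for $n=2$ and $n=3$. Infinitely many maximal arithmetic lattices contain a reflection. In each of them $W$ is an infinite normal subgroup, so $\delta(W)>\frac{n-1}{2}=\sigma_n$ by a theorem of Jaerisch \cite{Jae}. The threshold is also optimal for odd $n\leq19$. As $p$ ranges over the primes, the forms
$$-x_0^2+x_1^2+\dots+x_{n-1}^2+px_n^2$$
have distinct discriminants, so they define pairwise incommensurable lattices. Each contains the reflection subgroup of $O(n-1,1;\ZZ)$. This has finite covolume in $\HH^{n-1}$ by work of Vinberg and Kaplinskaya (see \cite{Vin85}), so its exponent is $n-2$.

Let $L$ be an even lattice of signature $(n,1)$. Let $\T(L)$ be the group of its isometries preserving a chamber of the group generated by the reflections in vectors of norm $2$. If $L$ is, up to sign, the Picard lattice of a complex projective K3 surface, then $\T(L)$ is the automorphism group of the surface, up to finite kernel and cokernel.

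\begin{corollary}
For each $\e>0$, only finitely many even lattices $L$ of signature $(n,1)$, over all $n\geq2$, have $\delta(\T(L))\leq n-1-\e$.
\end{corollary}

\begin{proof}
By theorem \ref{fat}, $n\leq N$, and $L$ contains $n+1$ independent vectors of norm $2$ whose products are at most $2\cosh(2R)$ in absolute value. They span one of finitely many non-degenerate lattices, and $L$ lies between this lattice and its dual.
\end{proof}

If $\T(L)$ virtually fixes a non-zero vector, then $\delta(\T(L))\leq\sigma_n\leq n-\frac32$. So the case $\e=\frac12$ contains the finiteness theorem for lattices with non-trivial exceptional lattice \cite[Corollary 1.2]{GMMRS}, though not the explicit bound on the rank proved there.

Following Kontorovich--Nakamura \cite{KN}, an infinite packing of $S^{n-1}=\RR^{n-1}\cup\{\infty\}$ by open balls, $n\geq3$, is \emph{crystallographic} if the complement of the balls is the limit set of a geometrically finite reflection group $W$. It is \emph{integral} if all the signed curvatures are integers. They proved a finiteness theorem under the stronger hypothesis of superintegrality, which provides an arithmetic reflection group of finite covolume. For the ambient arithmetic groups, this hypothesis may be dropped.

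\begin{corollary}
Up to conjugacy, the reflection groups of all integral crystallographic packings, in all dimensions, lie in finitely many arithmetic lattices.
\end{corollary}

\begin{proof}
Let $C$ be the convex core of a torsion-free subgroup of finite index in $W$. It has finite volume and totally geodesic boundary. By Miyamoto's theorem \cite{Miy}, $\Vol(C)\geq\rho_n\Vol(\partial C)$ for a constant $\rho_n>0$. Take $s>\frac{n-1}{2}$, and use the test function equal to $\cosh^{-s}u$ at distance $u\geq0$ from $C$. With $I=\int_0^\infty\cosh^{n-1-2s}u\,du$, this gives
$$\lambda_0(W)\leq\frac{s^2}{2s-n+2}\cdot\frac{I}{I+\rho_n}.$$
For $n\geq4$, the choice $s=n-2$ makes the right side less than $n-2$. For $n=3$ and $s=1+\eta$, the first factor is $1+O(\eta^2)$ and $I=O(1/\eta)$, so the same is true for small $\eta$. By fact 3, $\delta(W)\geq n-2+\e_n$, with $\e_n>0$ depending only on $n$. In particular $n<n_0$, and $W$ is absolutely irreducible by lemma \ref{frame}.

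There is a non-zero null vector $\xi$ such that the ball with unit normal $v$ has curvature $(v,\xi)$. Consider the $W$-invariant group
$$L=\{v\in\RR^{n,1}\mid(wv,\xi)\in\ZZ\text{ for all }w\in W\}.$$
It contains the normals of the balls, which $W$ permutes. By irreducibility, $L$ is discrete and spans $\RR^{n,1}$. The $W$-invariant quadratic forms make up a line, which is rational with respect to $L$. So $W$ lies in the arithmetic lattice of isometries preserving $L$, and theorem \ref{thin} applies.
\end{proof}

Our arguments do not give the classification of arithmetic reflection groups asked for in \cite{Agol}. The constants $n_0$ and $N$ are far larger than the known bounds for finite covolume, and the radius in theorem \ref{fat} comes from a compactness argument. We have also used the convexity of the chamber in an essential way, so we leave open the following.

\medskip
\emph{Question:} Does theorem \ref{thin} hold, with the same threshold, for subgroups generated by arbitrary elements of finite order?

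\end{document}
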